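# Buser's square root conjecture for pants decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic surface of genus $g$ with $n$ cusps has a pants decomposition whose curves have length $O(\sqrt{g+n})$, as conjectured by Buser. For closed Riemannian surfaces the bound is a universal constant times the square root of the area. We also show that every closed hyperbolic surface has a pants decomposition of total length at most $g^{4/3+o(1)}$.

## 1. Introduction

Doan, Parlier and Tan [DPT] bound the number of pants of bounded length in a hyperbolic surface, uniformly over moduli space. The complementary question is how short the pants can be if the whole surface is to be built from them.

The *Bers constant* $B_{g,n}$ is the least $L$ such that every hyperbolic surface of genus $g$ with $n$ cusps has a pants decomposition with all curves of length at most $L$. Buser conjectured that $B_{g,n}=O(\sqrt{g+n})$; see [B, Chapter 5] and [BP, Conjecture 1]. The best previous results are the following.

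* For closed surfaces, $\sqrt{6g}-2\le B_{g,0}\le 4\pi(g-1)$. The lower bound is Buser's [B]. The upper bound is Parlier's [P1], and its linear order goes back to Buser and Seppälä [BS].
* The conjecture holds for punctured spheres and hyperelliptic surfaces [BP], and in fixed genus with a constant depending on the genus [BPS].
* For the *sum* of the lengths, Parlier [P2] recently proved the upper bound $O((g\log g)^{3/2})$. Guth, Parlier and Young [GPY] showed that random surfaces need $g^{7/6-\varepsilon}$.

We prove the conjecture. All surfaces are orientable, logarithms are to base $2$, and $C$ denotes a universal constant that may change from line to line.

**Theorem A.** *We have $B_{g,n}\le C\sqrt{g+n}$. More generally, every compact connected Riemannian surface of negative Euler characteristic, with area $A$ and boundary lengths $b_i$, has a pants decomposition whose curves have length at most $C\left(A+\sum b_i^2\right)^{1/2}$.*

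Thus $B_{g,0}$ has order exactly $\sqrt g$. We also obtain the version of Buser's problem for maps to graphs, proposed by Guth [Gu].

**Corollary.** *Every closed Riemannian surface of area $A$ has a continuous map to a graph whose fibres all have length at most $C\sqrt A$.*

The main step is an estimate with exponent smaller than $1/2$.

**Theorem B.** *A closed Riemannian surface of genus $g\ge2$ and diameter $D$ has a pants decomposition whose curves have length at most $CDg^{1/3}\log^C g$.*

Weil–Petersson random surfaces have diameter $O(\log g)$ with probability tending to one [M]. They therefore have pants decompositions with all curves of length at most $g^{1/3+o(1)}$.

**Theorem C.** *Every closed hyperbolic surface of genus $g$ has a pants decomposition of total length at most $Cg^{4/3}\log^C g$.*

The optimal exponent for total length remains open, between $7/6$ and $4/3$.

**Outline.** As in Buser's argument, we remove pants one at a time by cutting along arcs. The difficulty is to keep every boundary component short.

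Section 3 shows that a small reserve of handles lets us join prescribed boundary points by disjoint short arcs. Section 4 shows that a few such arcs make it possible to remove almost all the remaining topology, with boundary lengths about $g^{1/3}$. This gives Theorem B in Section 5. Sections 6 and 7 remove the diameter hypothesis by induction on scales, and the gap between $1/3$ and $1/2$ absorbs all logarithmic losses.

We borrow the cross-metric model (see [CHM]), capping of boundaries (compare [BPS]), removal of balls of small area (compare [Gr]), and the random partitions of [MPX, MPVX].

## 2. Discrete surfaces

A *cross-metric surface* is a compact oriented surface $S$ with a finite embedded graph $\Gamma$. The graph is trivalent in the interior and meets $\partial S$ only in univalent endpoints. A *vertex* of $S$ is a trivalent vertex of $\Gamma$, and a *region* is a component of $S\setminus\Gamma$.

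Curves are in general position, and the *length* $|\gamma|$ is the number of crossings with $\Gamma$. Subsurfaces and cut surfaces inherit this structure. Distances are always intrinsic. A ball $B(x,t)$ is the union of the closed regions within distance $t$ of the region $x$. The *size* of $S$ is
$$\|S\|=\#\{\text{vertices}\}+2\sum_{\beta}|\beta|^2,$$
where $\beta$ runs over the boundary components. We call $S$ *capped* if all of these have length zero.

A *decomposition* is a finite family of disjoint simple closed curves, including $\partial S$, that cuts $S$ into spheres with at most three holes. If $S$ is connected and $\chi(S)<0$, discarding contractible curves and parallel copies leaves a pants decomposition. Let $w(S)$ be the least possible maximum length of a curve in a decomposition. If $S$ is cut along disjoint curves into pieces $S_i$, then $w(S)\le\max w(S_i)$.

**Lemma 1 (Capping).** *By attaching annuli to $\partial S$ one obtains a capped surface $\hat S$ with at most $\|S\|$ vertices and the following properties.*

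*Distances between points of $S$ are unchanged, and the annulus at $\beta$ lies within distance $|\beta|$ of $S$. Every decomposition of $\hat S$ gives one of $S$ by discarding some curves, isotoping the others without increasing their lengths, and adding $\partial S$.*

*Proof.* If $|\beta|=l\ge1$, attach $(\mathbb R/l\mathbb Z)\times[0,l+1]$, with the endpoints of $\Gamma$ at the points $(i,0)$. Extend $\Gamma$ by a brick wall, consisting of the circles at heights $1,\dots,l$ and the segments $\{i+j/2\}\times[j,j+1]$ for $0\le j<l$. This adds at most $2l^2$ vertices.

A simple arc in the annulus with both ends on $\beta$ is parallel to a subarc of $\beta$, of some length $d\le l$. The arc has length at least $d$. Indeed, either it reaches the outermost region, which costs at least $l$, or each crossing moves the centre of the current brick horizontally by at most $1$.

Disjoint arcs of this kind can be pushed into $S$ simultaneously. Closed curves contained in the annulus are contractible or peripheral and can be discarded. ∎

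A *ribbon surface* is a cross-metric surface in which $\Gamma$ consists of disjoint arcs, called *seams*, and every region is a disc. It is a thickened graph, with one node for each region and one edge, or ribbon, for each seam. A *rose* is a ribbon surface with one region. A rose with $k$ seams has $\chi=1-k$.

**Lemma 2 (Spines).** *Let $S$ be connected, with every point within distance $D\ge1$ of one of $m$ given regions. After removing some open discs from $S$, we can give the remainder $Y$ a ribbon structure with at most $m$ regions, such that:*

1. *Any disjoint family of interior curves and proper arcs in $Y$ can be isotoped, fixing endpoints, so that a member of ribbon length $j$ has length at most $3D(j+1)$ in $S$.*
2. *If $S$ is capped, all boundary components of $Y$ have ribbon length at most $6$.*

*If $S$ is already a ribbon surface, we may take $Y=S$ and just erase seams.*

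*Proof.* For a ribbon surface, erase the seams dual to a shortest-path forest rooted at the given regions. Disjoint chords in a new region can be isotoped to follow the corresponding tree, at cost at most $2D$ each. This proves (1).

In general, take a regular neighbourhood of $\Gamma$ and cut it into hexagons and rectangles by one transversal across each edge. Triangulate the rest of $S$, allowing loops and multiple edges. Add no nodes on the frontier of the neighbourhood, and put one node on each boundary component missing $\Gamma$.

The resulting graph contains $\partial S$, has edges of length $0$ or $1$, and realises the distances of $S$. Its faces are discs with at most six sides. Let $Y$ be its thickening, and apply the first paragraph with these edge lengths. ∎

In particular, $w(S)$ is at most the larger of $3D(w(Y)+1)$ and the longest boundary length of $S$.

### Cutting along arcs

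If $S'$ is obtained by cutting $S$ along a proper arc, then $S$ is the union of a copy of $S'$ and a pair of pants. This gives the first of three elementary facts.

**(F1)** If $S'$ results from successive cuts along arcs, and all boundary components at all stages have length at most $L$, then $w(S)\le\max(L,w(S'))$.

**(F2)** Suppose a boundary component of a connected ribbon surface has length $1$, or has length $2$ and meets two different seams. Cut along a seam that it meets. This merges it into another boundary component, whose length does not increase. Connectedness, genus and the number of regions are preserved.

Call the surface *reduced* if no such cut is possible. A reduced surface with at least two seams has all boundary lengths at least $3$. By Euler's formula, a reduced surface of genus $g$ with $m$ regions has at most $6g+3(m-1)$ seams.

**(F3)** A rose of genus at least $h$ has $2h$ seams such that cutting along all the others leaves a rose of genus $h$. To find them, cut seams until the genus is $h$. Then cut seams joining different boundary components until only one boundary component remains.

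### Cuts as operations on words

A *configuration* is a finite set of letters arranged in disjoint cyclic words, called cycles. To *switch* two letters is to exchange their successors:
$$(eU)(e'V)\longleftrightarrow(eVe'U).$$
A *shortcut* inserts two new letters at any chosen places and switches them.

One shortcut can merge two cycles. One shortcut can also detach $q-1$ consecutive letters as a cycle of length $q$, shortening the old cycle by $q-2$. Hence:

**(F4)** For $q\ge3$, a cycle of length $x$ can be split into cycles of length at most $q$ by at most $3x/q$ shortcuts, without creating any longer cycle.

Suppose now that the letters are points of $\partial S$, in their boundary order. Cut along an arc joining $e$ to $e'$, and let each of these two letters stand for the side of the arc that starts at that point. Since $S$ is oriented, the new boundary is described by switching $e$ and $e'$, *whatever route the arc takes*.

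We can therefore plan a sequence of switches and shortcuts in advance, switching each letter at most once. We place each new letter on the original $\partial S$, immediately before the letter that follows it when it is inserted. Any system of disjoint arcs joining the switched pairs then realises the plan.

## 3. Routing arcs through handles

**Lemma 3 (Routing).** *There is a universal constant $c$ with the following property. Let $n\ge2$, $D\ge1$ and $u\ge c\log^5 n$. Let $S$ be connected, of diameter at most $D$ and genus at least $un$.*

*Then any family of at most $n$ disjoint pairs of points of $\partial S\setminus\Gamma$ can be joined by disjoint arcs of length at most $uD$. The arcs can be chosen so that $S$ cut along them is connected and has diameter at most $uD$.*

*Proof.* Call the given points *terminals*. Steps 1–3 prove the first assertion.

Put $h=\lceil c_1n\log^2 n\rceil$, with $c_1$ a large constant. By Lemma 2 and (F3), it suffices to find arcs of length $O(\log^5h)$ in a rose of genus $h$ with $2h$ seams.

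**Step 1: many short handles.** Subdivide the region of the rose according to a balanced binary tree. The surface is now the thickening of a graph $G$ with degrees at most $3$, with $O(h)$ nodes and diameter $O(\log h)$.

We choose node-disjoint subgraphs, each of size $O(\log h)$, whose thickenings are one-holed tori. Suppose those already chosen have at most $h/6$ nodes in total. Delete the at most $h/2$ edges incident with them.

By deleting at most $h/4$ further edges, we can make every component have radius $O(\log h)$. To do so, grow a ball until the number of edges leaving it is at most a small constant times its number of nodes, then detach it and repeat. Until it stops, the ball grows geometrically.

Deleting an edge lowers the total genus by at most one, so some component has positive genus. After contracting a breadth-first tree in that component, two of the loops must interlace. These two edges and their tree paths to the root form the next subgraph.

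We obtain $\Omega(h/\log h)$ disjoint thin one-holed tori, each with boundary length $O(\log h)$. A shortest path meets $O(\log h)$ of them and can be diverted around each along its boundary. Their complement thus has diameter $O(\log^2h)$. In this complement, join a base point to all terminals, and once to each torus, by an embedded tree of depth $O(\log^2h)$.

Thickening gives a disc $\Delta$ with terminals and *handles* along its boundary. Each handle is a pair of ribbons with four consecutive feet, in the order $a\,b\,a\,b$. Disjoint chords of $\Delta$ can be realised with length $O(\log^2h)$ each. It remains to join the pairs by disjoint arcs that each pass through $O(\log^3h)$ ribbons.

We move strands in parallel bundles. By orientability, a bundle keeps its internal order when it passes through a ribbon.

**Step 2: gathering the terminals.** Draw $\Delta$ as the upper half-plane. For an interval $I$ of the axis, we lead its terminals, and the feet of its unspent handles, to the top of a box over $I$. At the top, the terminals will come first and the feet will follow in their original order.

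If $I$ has no terminal or no handle, go straight up. Otherwise, treat the parts to the left and right of the middle handle recursively, in two lower boxes. Above these boxes we read
$$T_1\;H_1\;\;a\,b\,a\,b\;\;T_2\;H_2,$$
where the $T_i$ are bundles of terminals and the $H_i$ are bundles of feet. Spend the middle handle by sending $H_1$ into the first foot $a$ and $T_2$ into the last foot $b$. They emerge at the other two feet, and the order becomes $T_1T_2H_1H_2$.

Apply this to the whole axis. The recursion has depth $O(\log h)$. At each depth at most $2n$ handles are spent, and each strand passes through at most one ribbon. That ribbon is an original one, since a middle handle has not previously been moved.

The part of $\Delta$ above the box is a new disc, with consecutive terminals followed by handles. Each extended terminal, and each new ribbon, passes through $O(\log h)$ original ribbons.

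**Step 3: sorting.** Draw the new disc as a rectangle, with the terminals on the left side and the handles along the bottom. Consider strands running from left to right. Say that a permutation has *cost* $(q,d)$ if it is realised by disjoint strands using the next $q$ handles, with each strand passing through at most $d$ ribbons. Costs add under composition.

Exchanging a lower bundle with the complementary upper bundle costs $(1,1)$. The lower bundle enters the first foot $a$, the upper bundle enters the first foot $b$, and both turn right on emerging.

Suppose $\pi_1,\pi_2$ have costs $(q_1,d_1),(q_2,d_2)$. Applying $\pi_1$ to the lower bundle and $\pi_2$ to the upper bundle then costs
$$(q_1+q_2+2,\ \max(d_1,d_2)+2).$$
Indeed, apply $\pi_1$, exchange the bundles, apply $\pi_2$, and exchange back. In particular, any two adjacent bundles can be exchanged at bounded cost.

To sort $t$ strands labelled $0$ or $1$, keeping the order within each label, sort the two halves and then exchange the two middle bundles. By induction this costs $(O(t),O(\log t))$. Sorting on one binary digit at a time realises any permutation at cost $(O(t\log t),O(\log^2t))$.

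Use this to make paired terminals adjacent, and join them. Steps 2 and 3 spend $O(n\log h)$ handles, which are available if $c_1$ is large. Each arc passes through $O(\log^3h)$ original ribbons, as required.

**Step 4: the diameter after cutting.** Choose a small boundary interval $I$ containing no terminal and no point of $\Gamma$. For one terminal $p$ of each pair, add two points $p^\pm$ immediately on either side of $p$, and pair them with new points of $I$. Route all these at most $3n$ pairs, but cut only along the original ones.

From any point, follow a shortest path of $S$ towards $I$. If it meets a cut arc, follow that side of the arc to $p^+$ or $p^-$, and then follow the auxiliary arc to $I$. After enlarging $c$, this gives the diameter bound. ∎

## 4. Many switches with few shortcuts

**Lemma 4 (Switching).** *Let $E$ be a sufficiently large integer, let $k\ge E^{30}$, and put $\ell=\lceil E^{12}k^{1/3}\rceil$. Consider a configuration of $2k$ letters with cycles of length at most $\ell$, in which some disjoint pairs of letters are declared active.*

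*There is a sequence of switches of distinct active pairs and at most $20k/E$ shortcuts such that:*

* *no cycle ever has length more than $20\ell$;*
* *at the end, all cycles have length at most $E$, and at most $k/E$ active pairs are unswitched.*

*Proof.* A pair ceases to be active once it is switched. We work in rounds while more than $k/E$ pairs are active. Each round begins and ends with all cycles of length at most $\ell$. It switches some number $j>0$ of active pairs and uses at most $8j/E$ shortcuts.

The rounds therefore use at most $8k/E$ shortcuts in all, and during them there are at most $3k$ letters. Afterwards, (F4) finishes the proof with at most $9k/E$ further shortcuts. It remains to construct a round.

**Case 1: some set of cycles of total length at most $2\ell$ contains $E$ active pairs.** Switch these pairs, and restore the length bound $\ell$ with at most six shortcuts.

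**Case 2: there is no such set.** Call a cycle *long* if its length exceeds $\ell/E$, and *short* otherwise. The number $b$ of long cycles is at most $3kE/\ell$. Since Case 1 fails:

* fewer than $E$ active pairs have both letters on short cycles;
* for each long cycle, fewer than $E$ active pairs join it to itself or to short cycles;
* fewer than $E$ active pairs join any two given long cycles.

As $E(b+1)\le k/(2E)$, at least $k/(2E)$ active pairs join distinct long cycles. Keep one for each pair of cycles so joined. This gives a simple graph $H$ on the $b$ long cycles, with degrees at most $\ell$ and with $\eta\ge k/(2E^2)$ edges. Put $J=E^8$. Our parameters satisfy
$$\eta\ge4\ell,\qquad b\ge8,\qquad \frac{\eta}{b\ell}\ge\frac1{6E^3},\qquad \frac{\ell^2}{bJ^4}\ge1. \tag{1}$$

*Random couples.* Order the long cycles uniformly at random and group consecutive ones into $\lfloor b/2\rfloor$ ordered *couples*. Divide each cycle into $J$ consecutive blocks of at most $2\ell/J$ letters.

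Independently in each cycle, number the blocks $1,\dots,J$ starting from a uniformly random block. Number forwards in the first member of a couple and backwards in the second. A couple $(A,A')$ then reads
$$A=(A_1\cdots A_J),\qquad A'=(A'_J\cdots A'_1).$$
The *level* of a letter is the number of its block.

A *candidate* is a set $\{(A,A'),(B,B')\}$, involving four distinct cycles, such that $AB$ and $A'B'$ are edges of $H$. It is an *exchange* if $(A,A')$ and $(B,B')$ are couples and the four letters of these two edges have the same level. Two exchanges *conflict* if they have the same level and share a couple.

There are at least $\eta(\eta-2\ell)\ge\eta^2/2$ candidates. Each is an exchange with probability $\Omega(b^{-2}J^{-3})$.

Condition on a given candidate being an exchange, and on the numbering of its four cycles. A conflicting exchange through $(A,A')$ is determined by one letter in each of two specified blocks. This leaves at most $(2\ell/J)^2$ possibilities. Since $H$ is simple, its other couple must consist of two new cycles, so each possibility occurs with probability $O(b^{-1}J^{-2})$. The same holds for $(B,B')$. The expected number of conflicts is therefore at most
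$$\Lambda=\frac{C\ell^2}{bJ^4},$$
and $\Lambda\ge1$ by (1).

Retain each exchange independently with probability $1/(2\Lambda)$, and then discard those in conflict with another retained exchange. A retained exchange survives with probability at least $1/2$. The expected number of survivors is thus
$$\Omega\!\left(\frac{\eta^2}{b^2J^3\Lambda}\right)=\Omega\!\left(Jb\Big(\frac{\eta}{b\ell}\Big)^2\right)=\Omega(E^2b).$$
Since $E$ is large, we can fix an outcome with at least $Eb$ exchanges and no conflicts.

*Performing the exchanges.* Merge each couple by one shortcut into
$$(x\,A_1\cdots A_J\,y\,A'_J\cdots A'_1).$$
Perform the exchanges one at a time, in increasing order of level, by switching their two active pairs. We claim that just before level $i$, each couple corresponds to a separate cycle of the form
$$(O\;A_i\cdots A_J\,y\,A'_J\cdots A'_i),\qquad |O|\le1+8(i-1)\ell/J. \tag{2}$$

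This holds for $i=1$. An exchange of level $i$ involves two cycles
$$(O\,P\,e\,Q\;I\;Q'f\,P'),\qquad(\tilde O\,\tilde P\,\tilde e\,\tilde Q\;\tilde I\;\tilde Q'\tilde f\,\tilde P').$$
Here $PeQ$ and $Q'fP'$ are the blocks of level $i$, the inner word $I$ consists of $y$ and all higher levels, and the second cycle is written in the same way. Switching $e,\tilde e$ merges the two cycles. Switching $f,\tilde f$ then splits the result into
$$(O\,P\,e\,\tilde Q\;\tilde I\;\tilde Q'\tilde f\,P'),\qquad(\tilde O\,\tilde P\,\tilde e\,Q\;I\;Q'f\,\tilde P').$$

Both inner words are intact and lie in different cycles. Each outer word has grown by at most the length of four blocks. Every couple takes part in at most one exchange of level $i$, so (2) persists.

Between exchanges all cycles thus have length at most $8\ell+2$, and during an exchange at most $16\ell+4\le20\ell$. Finally, restore the bound $\ell$ by (F4). The round has used at most $16b$ shortcuts and switched at least $2Eb$ active pairs. ∎

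## 5. Surfaces of small diameter

**Proposition 5.** *Let $g\ge2$ and $D\ge1$. Suppose a connected cross-metric surface $S$ has genus at most $g$, and its diameter and all its boundary lengths are at most $D$. Then*
$$w(S)\le CDg^{1/3}\log^Cg.$$

*Proof.* By Lemmas 1 and 2, (F1) and (F2), it suffices to treat a rose of genus at most $g$ with at most $6g$ seams and boundary lengths at most $6$. Put $u=\lceil c'\log^5(6g)\rceil$, with $c'$ a large constant, and $E=u^5$. We prove the following by induction on $k$.

> A rose $Y$ of genus at most $g$, with $k$ seams and boundary lengths at most $E^2$, satisfies $w(Y)\le E^{31}k^{1/3}$.

If $k<E^{30}$, cutting along all seams gives $w(Y)\le2k$, which suffices. If $Y$ is not reduced, use (F2), (F1) and induction. So assume that $k\ge E^{30}$ and that $Y$ is reduced. Its genus is then at least $k/6$.

Put $n=\lceil20k/E\rceil$ and $h=un\le21k/u^4$. By (F3), reserve $2h$ seams so that cutting along all other seams leaves a rose $Y_0$ of genus $h$.

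Take the endpoints of all seams as letters, and declare the endpoint pairs of unreserved seams active. Lemma 4 gives a plan with at most $n$ shortcuts. Their endpoints lie on $\partial Y$, hence on $\partial Y_0$. Join them in $Y_0$ by Lemma 3. The resulting arcs have length at most $u$, and are disjoint from each other and from all unreserved seams.

Now cut $Y$ in the order given by the plan, and call the result $Y'$. Each letter contributes at most $u$ to the length of its boundary component, and nothing else contributes. All intermediate boundary lengths are therefore at most
$$20u\lceil E^{12}k^{1/3}\rceil\le E^{31}k^{1/3}.$$
The boundary lengths of $Y'$ are at most $uE\le E^2$.

The ribbon surface $Y'$ can also be obtained by cutting $Y_0$ along the routed arcs and regluing the unswitched unreserved seams. By Lemma 3 it is connected and has diameter at most $u$. Each cut raises $\chi$ by one, so
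$$k':=1-\chi(Y')\le 2h+k/E\le k/(6u)^3.$$

Lemma 2 turns $Y'$ into a rose with $k'$ seams, without increasing boundary lengths. By induction,
$$w(Y')\le\max\Big(E^2,\ 3u\big(E^{31}k'^{1/3}+1\big)\Big)\le E^{31}k^{1/3}.$$
Now apply (F1). ∎

## 6. Passing to a smaller scale

The next lemma cuts a surface into pieces of small diameter and a remainder of controlled genus.

**Lemma 6.** *Let $r,m\ge1$. Let $S$ be connected and capped, with at most $mr^2$ vertices, and covered by $n$ balls of radius $r$. Let $K\ge\max(2,m,n)$, and write $x\lesssim y$ for $x\le Cy\log^CK$.*

*Then $S$ can be cut along disjoint curves of length $\lesssim r$ into a possibly empty or disconnected surface $W$ and further pieces, each of diameter $\lesssim r$ and size $\lesssim mr^2$. We can arrange whichever of the following we wish:*

**(a)** *$W$ has total genus $\lesssim m$ and is covered by $O(m)$ balls of radius $\lesssim r$.*

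**(b)** *$W$ is empty or connected, with diameter $\lesssim D$ and genus $\lesssim mD/r$, where $D=r+\operatorname{diam}S$.*

*Proof.* **Cells.** We use the exponential shifts of [MPX, MPVX]. Let $x_1,\dots,x_n$ be the centres of the balls, and let the $\delta_i$ be independent exponential variables of mean $r$. Assign each region $y$ to the index $i$ maximising
$$f_i(y)=\delta_i-d(x_i,y).$$
The regions assigned to $i$ form a *cell*. A shortest path from a region of that cell to $x_i$ stays in the cell and has length at most $r+\delta_i$.

For a fixed region $y$,
$$\Pr\big(\text{at least $j+1$ of the }f_i(y)\text{ are within $t$ of their maximum}\big)\le(1-e^{-t/r})^j. \tag{3}$$
To see this, condition on the $(j+1)$st largest value $\tau$ and on which $j$ values exceed it. These $j$ values are independent. By memorylessness, each is at most $\tau+t$ with probability at most $1-e^{-t/r}$.

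Taking $t=2$, a given vertex touches at least two cells with probability at most $2/r$, and three cells with probability at most $4/r^2$. Taking $t=4r$ controls the number of cells containing a region of $B(x_i,2r)$. By Markov's inequality and union bounds, we can choose the $\delta_i$ so that:

* $O(mr)$ vertices touch at least two cells, and $O(m)$ touch three;
* every cell has diameter $\lesssim r$;
* every $B(x_i,2r)$ contains regions of $\lesssim1$ cells.

The last property shows that the adjacency graph of the cells has diameter $\lesssim D/r$.

**Walls and marks.** The edges of $\Gamma$ separating different cells form the *wall graph*, whose nodes have degree $2$ or $3$. Let $U$ be a thin neighbourhood of it, and shrink the cells by removing the interior of $U$. The total length of $\partial U$ is $O(mr)$.

Call a component of $U$ *small* if its wall graph is a circle with at most $r$ nodes. The other components have $O(m)$ boundary circles in all, and total first Betti number $O(m)$. On each of their boundary circles place *marks*, at least one per circle and at spacing at most $r$. This takes $O(m)$ marks.

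For (b) we add more marks. If any cell has a mark, take one such cell as the root of a breadth-first tree in the adjacency graph. Keep the subtree joining the root to all marked cells. It has $\lesssim mD/r$ edges. It has $O(m)$ leaves, and hence maximum degree $O(m)$. For each edge of this subtree, choose a wall edge between the two cells and put a mark on each side of it.

In both versions, cell $i$ has $n_i=O(m)$ marks. Every component of $U$ either has marks on all its boundary circles, or is small and unmarked.

**Construction of $W$.** Start with the marked components of $U$. Fix $u\lesssim1$ large enough to apply Lemma 3 to $4n_i$ pairs, for every $i$. Treat each marked cell as follows.

If its genus is less than $4un_i$, add the whole cell to $W$.

Otherwise, regard its marks as letters. Plan $n_i-1$ shortcuts, with endpoints next to the marks, that join the marks in the pattern of a balanced binary tree. By (F4), at most $3n_i$ further shortcuts reduce all cycles to length at most $3$. Realise all these shortcuts in the cell by Lemma 3, and add thin neighbourhoods of the arcs to $W$. What remains of the cell is connected, and its diameter and boundary lengths are $\lesssim r$.

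The pieces outside $W$ are these remainders, the unmarked cells, and the unmarked annuli of $U$. Each has diameter and boundary lengths $\lesssim r$, and total boundary length $\lesssim mr$. Hence each has size $\lesssim mr^2$.

**Properties of $W$.** Let $\mu=\sum n_i$. The cells added whole have total genus $\lesssim\mu$. We form $W$ from them and the marked components of $U$ by gluing along at most $\mu$ circles and attaching $O(\mu)$ bands. Thus $W$ has total genus $\lesssim m+\mu$. Every point of $W$ is within distance $\lesssim r$ of a mark. This proves (a) and the genus bound in (b).

Any two marks of one cell are at distance $\lesssim r$ in $W$, either through the cell or along the binary tree of arcs. In version (b), each edge of the chosen subtree gives two marks at distance at most $1$ in $W$. So $W$ is connected, of diameter $\lesssim r\cdot D/r=D$. ∎

## 7. The square root bound

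The logarithms in Lemma 6 involve the covering number $n$. To control it, we first remove the parts of the surface where balls contain very few vertices.

**Lemma 7 (Pruning).** *Let $s\ge10$ be an integer and let $m\ge1$. Let $S$ be connected and capped, with at most $ms^2$ vertices.*

*By repeatedly cutting along curves of length at most $s$ and capping, we can turn $S$ into pieces with at most $s^2$ vertices each, together with a surface $S'$ that has no more vertices than $S$. We can arrange whichever of the following we wish:*

**(a)** *$S'$ is covered by $O(m^2)$ balls of radius $11s$.*

**(b)** *$S'$ is connected, has diameter at most $2\operatorname{diam}S+20s$, and is covered by $O(m^2(1+\operatorname{diam}S/s))$ balls of radius $11s$.*

*Proof.* Put $\varepsilon=1/(400m)$. Call a region $x$ of $S$ *thick* if $B(x,2s)$ contains at least $\varepsilon s^2/400$ vertices. A maximal family of thick regions at mutual distances greater than $5s$ has $O(m^2)$ members, because these balls are disjoint.

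Let $F$ consist of this family and a base region. For (b), add the regions along shortest paths from the family to the base region. Every thick region is within $5s$ of $F$. It suffices to reach a surface in which every region is within $10s$ of $F$, without altering the regions within $9s$ of $F$.

Give original vertices weight $\varepsilon$, and vertices created by capping weight $1$. Each step will decrease the total weight of the remaining surface. This weight therefore stays at most $s^2/400$.

Suppose a region $y$ of the current surface is at distance greater than $10s$ from $F$, possibly infinite. If its component has no vertex, split off that component. Otherwise, let $a(t)$ and $b(t)$ count the original and the new vertices, respectively, with all three corners in $B(y,t)$. Let $\lambda(t)$ count the vertices with one or two corners in that ball.

The weight bound gives $b(s)\le s^2/400$. We also have $a(s)<\varepsilon s^2/400$. Otherwise, since cutting and capping never shorten distances between surviving points, the original region at a corner of a counted original vertex would be thick. It would then be unaltered and within $5s$ of $F$, contrary to the choice of $y$.

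We claim that some integer $1\le t<s$ satisfies
$$2\lambda(t)^2<\varepsilon a(t)+b(t). \tag{4}$$
Suppose not. The right side is positive for $t\ge1$, and the increments from $t$ to $t+1$ satisfy $\Delta a+\Delta b\ge\lambda(t)$. So at each step either
$$\Delta a\ge\max\big(1,\sqrt{\varepsilon a/8}\big)\qquad\text{or}\qquad\Delta b\ge\max\big(1,\sqrt{b/8}\big).$$
In either case $\sqrt{a/\varepsilon}+\sqrt b$ increases by at least $1/9$. At $t=s$ it is then at least $(s-1)/9\ge s/10$, contradicting the bounds on $a(s)$ and $b(s)$.

For $t$ as in (4), cut along the frontier of $B(y,t)$, pushed slightly inwards, and cap both sides. The cut has total length at most $\lambda(t)\le s$. The removed piece has at most $2(a(t)+b(t))\le s^2$ vertices after capping.

The remaining surface loses $a(t)+b(t)$ vertices and gains at most $2\lambda(t)^2$ new ones. By (4), both its weight and its number of vertices strictly decrease. The process therefore terminates. ∎

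**Theorem 8.** *There is a universal constant $M$ with the following property. Let $R\ge1$ and $k\ge2$ be real numbers, and let $S$ be connected and capped, with at most $kR^2$ vertices. If either $k=2$ or $\operatorname{diam}S\le R$, then*
$$w(S)\le MRk^{2/5}.$$

*Proof.* Put $Q=Q_0k^{1/100}$. We choose the large constant $Q_0$ first and $M$ afterwards. Here $x\lesssim y$ means $x\le Cy\log^CQ$, with $C$ independent of $Q_0$ and $M$. Note that $k\le Q^{100}$, and that
$$x\lesssim Rk^{1/3}Q^{4/3}\quad\Longrightarrow\quad x\le CRk^{1/3}Q^2\le MRk^{2/5} \tag{5}$$
once $M$ is large. We use induction on $\lfloor\log R\rfloor$, for all $k$ simultaneously.

**The case $R\le Q^2$.** Cut off the genus of each region by a separating curve of length zero. The parts removed have $w=0$. The rest has the same diameter and planar regions, so its genus is $O(kR^2)=O(kQ^4)$.

If $\operatorname{diam}S\le R$, apply Proposition 5 and (5). If $k=2$, both genus and diameter are bounded in terms of $Q_0$, and Proposition 5 again suffices.

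**The case $R>Q^2$.** Put $s=\lfloor R/Q\rfloor$ and $m=4kQ^2$, so that $kR^2\le ms^2$. Apply Lemma 7, in version (a) if $k=2$ and in version (b) otherwise. The pieces split off satisfy the required bound, by induction with parameters $(s,2)$. By Lemma 1, it remains to bound $w$ on each component of $S'$.

Such a component is covered by $Q^{O(1)}$ balls of radius $r=11s$. Apply Lemma 6(b) with $K=Q^{O(1)}$.

First consider $W$. If $k>2$, then $D=O(R)$ in that lemma. So $W$ has diameter and boundary lengths $\lesssim R$, and genus $\lesssim kQ^3$. Proposition 5 gives $w(W)\lesssim Rk^{1/3}Q$, and (5) applies.

If $k=2$, the covering bound gives $D=O(m^2r)$, and $m$ depends only on $Q_0$. Proposition 5 then bounds $w(W)$ by $R$ times a constant depending only on $Q_0$. This suffices for large $M$.

Now consider the other pieces. There is a number $P=C\log^CQ\ge2$ such that their boundary lengths are at most $PR/Q$ and, after capping, each has diameter at most $PR/Q$ and at most $PkR^2$ vertices. Choose $Q_0$ so that $Q\ge P^3$ whenever $Q\ge Q_0$. Put
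$$R'=PR/Q,\qquad k'=kQ^2/P.$$
Then $1\le R'\le R/2$, $k'\ge2$ and $k'R'^2=PkR^2$. By induction, each capped piece satisfies
$$w\le MR'k'^{2/5}=MRk^{2/5}\,(P^3/Q)^{1/5}\le MRk^{2/5}.$$
Lemma 1 completes the proof. ∎

Capping and taking $k=2$ shows that every connected cross-metric surface satisfies
$$w(S)\le C\sqrt{\|S\|}. \tag{6}$$

## 8. Proofs of the main results

We use the standard fine triangulations of a compact Riemannian surface $X$. For closed $X$ one may take Delaunay triangulations of nets, as in [CHM].

For sufficiently small $\varepsilon$, there is such a triangulation with edges of length at most $\varepsilon$, with $O(A/\varepsilon^2)$ triangles, and with $O(b_i/\varepsilon)$ edges on the $i$th boundary component. Its triangles have bounded shape, and its combinatorial diameter is $O(\operatorname{diam}X/\varepsilon)$. The implied constants are universal; only the threshold for $\varepsilon$ depends on $X$.

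**Proof of Theorems A and B.** Let $\Gamma$ be the dual graph of the triangulation. Then $\|X\|\le C(A+\sum b_i^2)/\varepsilon^2$. A disjoint family of curves can be isotoped into a thin neighbourhood of the $1$-skeleton, so that a curve with $j$ crossings has Riemannian length at most $\varepsilon(j+1)$.

Thus (6) gives the Riemannian statement of Theorem A, and Proposition 5 gives Theorem B.

For a hyperbolic surface with cusps, first remove the disjoint cusp neighbourhoods bounded by horocycles of length $1$. Then $A+\sum b_i^2\le2\pi(2g-2+n)+n$. Replace the resulting pants curves by their geodesic representatives. ∎

**Proof of the Corollary.** Let the triangulation have $N$ triangles, and work in its piecewise linear structure. Remove small discs about its nodes, and use its edges as seams. Since valences are bounded, this ribbon surface has size $O(N)$.

Take a decomposition given by (6). Discard its contractible curves and straighten the others in each triangle, which does not increase crossings. Every complementary piece, including the removed discs, is now a union of $O(\sqrt N)$ polygons with at most six sides.

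Subdivide these polygons barycentrically. Choose a piecewise linear function that vanishes on the curves and has distinct positive values at all other nodes. Every component of a level set is one of the curves or lies in a single piece. It therefore has length $O(\varepsilon\sqrt N)=O(\sqrt A)$. The quotient map to the Reeb graph of the function is the required map. ∎

**Proof of Theorem C.** A closed hyperbolic surface contains an embedded graph with $O(g)$ edges of bounded length, whose complementary components are discs and annuli with at most three edges on each boundary walk. This is Buser's triangulation theorem [B, Theorem 4.5.2]; see also [P2, Section 2].

It therefore suffices to prove the following claim, for some $T\le C\log^Cg$.

> A connected ribbon surface with $N=O(g)$ seams and boundary lengths at most $6$ has a decomposition of total length at most $TN^{4/3}$.

Let $P=C\log^Cg$ be large enough to bound the logarithmic factors below, none of which depends on $r$. Put $r=(24P)^2$. We use induction on $N$.

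If $N<r^2$, cutting along all seams gives total length $O(N^2)=O(r^2N)$, which suffices if $T\ge Cr^2$.

Otherwise, cap the surface. It then has at most $24N$ vertices and $O(N)$ regions. Apply Lemma 6(a), with $m=24N/r^2$ and a ball about every region. By Proposition 5, the pieces outside $W$ have decompositions with all lengths at most $PrN^{1/3}$.

Cap the components of $W$, apply Lemma 2 to the centres of the $O(m)$ covering balls, and reduce by (F2). This gives ribbon surfaces with boundary lengths at most $6$ and at most $Pm<N$ seams in total. By induction they have decompositions of total ribbon length at most $T(Pm)^{4/3}$. The curves needed to undo the reductions have ribbon length at most $6$. A curve of ribbon length $j$ gives a curve of length at most $Pr(j+1)$ in the original surface.

Assemble these decompositions using Lemma 1, and discard redundant curves. Only $O(N)$ curves remain, so their total length is at most
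$$CPrN^{4/3}+Pr\,T\left(\frac{24PN}{r^2}\right)^{4/3}\le\Big(CPr+\frac T2\Big)N^{4/3}.$$
Taking $T=Cr^2$ with $C$ large closes the induction. ∎
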